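\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ol}{\overline}
\newcommand{\two}{\mathbf{2}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introA}{Theorem \ref{th:main}}
\newtheorem*{introB}{Theorem \ref{th:wightman}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
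\newtheorem{example}[theorem]{Example}

\title{The Wightman axioms for unitary functorial field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a unitary field theory in the functorial sense of Segal gives rise to a quantum field theory in the sense of Wightman, in every dimension $d\ge 2$ and with fermions allowed.
The correlation functions on large flat tori have convergent subsequences, and every limit is invariant under the whole Euclidean group.
Local operators with at most power-law growth at short distances become Wightman fields.
These commute or anticommute according to their spin, and admit a CRT operator.
We assume no mass gap, uniqueness of the vacuum, stress tensor or path integral measure.
The main new point is that unitarity prevents the limit from remembering the axes of the tori.
We prove this by comparing chessboard estimates in rotated frames.
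\end{abstract}

\tableofcontents

\section{Introduction}

\begin{flushright}
\emph{``\dots the Main Problem of quantum field theory turned out to be to kill it or cure it\dots''}\\
R.~F.~Streater and A.~S.~Wightman
\end{flushright}

Pauli's spin-statistics theorem concerns fields on Minkowski spacetime.
At spacelike separation, fields of half-integer spin anticommute and fields of integer spin commute.
The theorem has its classical home in the Wightman axioms \cite{SW}, which Osterwalder and Schrader translated into properties of correlation functions on Euclidean space \cite{OS}.
Segal proposed a different foundation, in which a field theory is a representation of a category of compact Riemannian bordisms \cite{Segal,KS,ST}; see \cite{Freed} for a survey.
This framework has a spin-statistics theorem of its own.
Freed and Hopkins proved it for invertible topological theories \cite{FH} and Stehouwer for all unitary topological theories \cite{Ste}; see also \cite{JF,KMS,MW}.
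It says that two gradings on the state space of a closed manifold agree.

To obtain Pauli's statement from this, one must first know that a functorial theory has fields on Minkowski spacetime at all.
That is the question we address.
Kontsevich and Segal construct unitary evolution on real-analytic globally hyperbolic bordisms with compact slices and discuss field operators there \cite{KS}.
McNamara and Wang reconstruct a unitary functorial theory from its partition function \cite{MW}.
For conformal theories there are routes to the Wightman axioms that rely on conformal symmetry and operator product expansions \cite{KQR,AMT}.
We know of no earlier derivation of the Wightman axioms from Segal's axioms for a general theory.

\subsection*{Unitary field theories and flat tori}

A functorial theory assigns correlation functions of local operators to closed manifolds.
We use only flat tori.
A flat torus can be cut along any flat subtorus of codimension one, and gluing then writes its correlation functions as traces on a Hilbert space.
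Unitarity says that reflecting a slab takes the adjoint of its operator.
The functorial spin-statistics theorem says that gluing with the antiperiodic spin structure gives the ordinary trace.
We record these properties in Definition \ref{def:flat} and call the result a \emph{flat field theory}.
Every unitary Segal theory with a nonzero antiperiodic torus partition function has an underlying flat field theory (Proposition \ref{prop:segal}).
We make no use of gluing along corners or of complex metrics.

\subsection*{Infinite volume and rotations}

The natural way to reach $\R^d$ is to let the sides of a rectangular torus tend to infinity.
Bounds that are uniform in the volume come from the chessboard method of constructive field theory \cite{Gue,SS,FS,FILS}, which needs nothing beyond the properties just listed.
The limit is translation invariant, and reflection positive with respect to the coordinate hyperplanes.

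The difficulty is rotation invariance, without which there is no Lorentz group.
A torus has only finitely many rotational symmetries.
If the theory has several phases, the limit might well select one that is aligned with the axes.
The same difficulty occurs in concrete models: the construction of $\Phi^4_3$ from tori in \cite{GH} gives reflection positivity and translation invariance, but not rotation invariance.

\subsection*{Main results}

\begin{introA}
In a flat field theory, consider the normalized correlation functions on rectangular tori with fixed axes, all of whose sides tend to infinity.
They have convergent subsequences.
Every limit is invariant under $\R^d\rtimes\Spin_d$ and reflection positive with respect to every hyperplane.
\end{introA}

Wightman fields are tempered distributions, so they can only come from operators that are not too singular at short distances.
We call the local operators \emph{tempered} if their $2^d$-point functions on a cubic torus of side $r$ grow at most like a power of $1/r$ as $r\to0$ (Definition \ref{def:tempered}).

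\begin{introB}
If the local operators are tempered, every such limit is the family of Schwinger functions of a Wightman theory, whose vacuum need not be unique.
Its fields commute or anticommute at spacelike separation according to their spin, and it has a CRT operator.
\end{introB}

The proof of the first theorem has three steps.
To an observable and an orthonormal frame we attach a seminorm, which measures the growth of the partition function when the observable is inserted in a sparse periodic array.
Cutting such an array along a second frame gives a mean value inequality, and a maximum principle shows that the seminorm does not depend on the frame.
Next we use very thin slabs to show that the limit respects an arbitrary reflection, provided the observable lies in the mirror.
This gives rotation invariance for collinear configurations.
Finally, that special case bounds momentum by energy, and the resulting analyticity extends the invariance to all configurations.
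The passage to Wightman fields then follows the standard lines of \cite{OS,GJ,FHe}.
We include it because our bounds make it short.

\section{Unitary field theories on tori}

\subsection{Local operators}

Fix $d\ge2$, and write $e_0,\dots,e_{d-1}$ for the standard basis of $\R^d$.
A unit vector $v$ defines an element $\theta_v\in\Pin^+_d$ covering the reflection in $v^\perp$.
Let $(-1)^{2s}$ be the nontrivial element of $\ker(\Spin_d\to SO_d)$.
Then
\[
\theta_v^2=1,\qquad \theta_{-v}=(-1)^{2s}\theta_v,\qquad g\theta_vg^{-1}=\theta_{gv}\quad(g\in\Spin_d).
\]
We write $\tau_a$ for translation by $a$, $(-1)^F$ for the grading operator of a super vector space, and $|\cdot|$ for parity.

\begin{definition}
A \emph{space of local operators} is a complex super vector space $V$ with an even action of $\Pin^+_d$, linear on $\Spin_d$ and antilinear on its complement, which is a countable direct sum of finite-dimensional continuous representations.
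An \emph{insertion} is a finite linear combination of monomials
\[
\partial^{\alpha_1}O_1(x_1)\cdots\partial^{\alpha_n}O_n(x_n),\qquad O_j\in V,\quad x_1,\dots,x_n\in\R^d\text{ distinct}.
\]
Monomials are multilinear in the $O_j$ and their factors supercommute.
The empty monomial is written $1$.
The \emph{support} of an insertion is the set of points that occur in it.
\end{definition}

Insertions with disjoint supports can be multiplied.
The group $\R^d\rtimes\Pin^+_d$ acts by $g\cdot O(x)=(gO)(gx)$, and on derivatives by the chain rule.
Orientation-reversing elements act antilinearly and reverse the order of the factors.
The Lie algebra $\mathfrak{so}_d$ also acts on insertions, and it does not enlarge supports.

\subsection{Flat field theories}

A \emph{flat spin torus} is a quotient $T=\R^d/\Lambda$ together with a homomorphism $\Lambda\to\{1,(-1)^{2s}\}$, which lifts $\Lambda$ to $\R^d\rtimes\Spin_d$.
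An insertion on $T$ is one in which the points of each monomial are distinct modulo $\Lambda$, with each factor taken up to the lifted action of $\Lambda$.
A \emph{rectangular torus} is an orthogonal product of circles.
It always carries the spin structure that is antiperiodic along each of them.

\begin{definition}\label{def:flat}
A \emph{flat field theory} consists of a space of local operators $V$ and, for every flat spin torus $T$, a linear functional $Z_T$ on the insertions on $T$, with the following properties.
\begin{enumerate}[(F1)]
\item $Z_{gT}(gW)=Z_T(W)$ for $g\in\R^d\rtimes\Spin_d$, and $Z_{gT}(gW)=\ol{Z_T(W)}$ for orientation-reversing $g$.
\item $Z_T(O_1(x_1)\cdots O_n(x_n))$ is a smooth function of $\Lambda$ and the points. Derivatives in an insertion are evaluated by differentiating this function.
\item For every unit vector $v$ and flat spin torus $Y=v^\perp/\Lambda_0$ there is a Hilbert space $\cH_Y$. For every insertion $W$ on the slab $Y\times(a,b)$, with $v\cdot x$ as second coordinate, there is a trace class operator $X_{a,b}(W)$ on $\cH_Y$. It is linear in $W$ and satisfies
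\begin{gather*}
X_{a,b}(W)X_{b,c}(W')=X_{a,c}(WW'),\qquad X_{a+t,b+t}(\tau_{tv}W)=X_{a,b}(W),\\
X_{a,b}(W)^\dagger=X_{-b,-a}(\theta_vW).
\end{gather*}
If $T$ is obtained by gluing the ends of $Y\times[a,b]$, then
\[
Z_T(W)=\Tr\big(U_T\,X_{a,b}(W)\big)
\]
for a unitary $U_T$ independent of $W$. If $T=Y\times S^1_{ap}$ is the product with an antiperiodic circle, then $U_T=1$.
\item $Z_T(1)\ne0$ for some rectangular torus $T$.
\end{enumerate}
\end{definition}

Definition \ref{def:flat} is the only hypothesis of this paper.
We now explain why it is part of Segal's axioms.
These exist in several versions \cite{Segal,KS,ST}, which differ in matters of functional analysis that will not concern us.

By a \emph{unitary Segal theory} we mean the following.
It assigns a locally convex super vector space $E(Y)$ to each closed $(d-1)$-manifold with a germ of Riemannian spin collar, and a continuous even operator to each Riemannian spin bordism.
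The assignment respects gluing, disjoint unions and isometries, and is smooth in families.
Gluing the two ends of a bordism takes the supertrace.
Orientation reversal corresponds to complex conjugation, as in \cite{FH,Ste}.
For product collars the resulting Hermitian forms are positive, and bordisms give trace class operators on the Hilbert completions.
Following \cite{KS}, a \emph{local operator} is a family of vectors in the spaces $E(S^{d-1}_r)$, $r>0$, compatible with the flat annuli.
Oriented theories are included, by forgetting the spin structure.

\begin{proposition}\label{prop:segal}
Suppose a unitary Segal theory satisfies (F4), and let $V$ be a countable direct sum of finite-dimensional $\Pin^+_d$-invariant graded spaces of its local operators.
Then its correlation functions on tori form a flat field theory.
\end{proposition}

\begin{proof}
Correlation functions are defined by removing small balls and inserting the given vectors.
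Rotations act on local operators through isometries of the spheres, and reflections act antilinearly through the reflection structure.
We pass from super Hilbert spaces to $\Z/2$-graded Hilbert spaces as in \cite[Appendix B]{Ste}.
This multiplies conjugation by a square root of $-1$ on odd vectors, after which it reverses the order of factors.
Now (F1) is compatibility with isometries and orientation reversal, and (F2) is smoothness in families.

For (F3), let $\cH_Y$ be the Hilbert completion of $E(Y)$.
Let $X_{a,b}(W)$ be the operator of the slab with balls removed, read as a bordism from the slice at $b$ to the slice at $a$.
The three identities express gluing, isometry invariance and unitarity.
The supertrace formula gives $Z_T(W)=\Tr(U_TX_{a,b}(W))$, where $U_T$ is $(-1)^F$ times the unitary that implements the gluing isometry.

For $T=Y\times S^1_{ap}$ we have $U_T=(-1)^F(-1)^{2s}$, which is trivial by the functorial spin-statistics theorem.
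We recall the argument of \cite{FH,Ste}.
Let $X$ be the operator of an empty slab.
Bending the slab turns $X$ into a vector in $\cH_Y\otimes\ol{\cH_Y}$ of squared norm $\Tr(X^\dagger X)$.
The double of the bent slab is $Y\times S^1_{ap}$, so $\Tr(U_TX^\dagger X)=\Tr(X^\dagger X)$.
Since $U_T$ is a unitary involution commuting with $X$, it is the identity on the range of $X$.
Every slab begins and ends with an empty slab, so we may replace $\cH_Y$ by the closed span of these ranges.
\end{proof}

From now on we fix a flat field theory.

\begin{lemma}\label{lem:spinstat}
If $O\in V$ satisfies $(-1)^{2s}O=-(-1)^FO$, then every correlation function containing $O$ vanishes.
\end{lemma}

\begin{proof}
We may assume that $O$ is homogeneous.
Let $A=O(x)$ lie in $Y\times(0,L)$, and let $T=Y\times S^1_{ap}$ have length $2L$.
By (F3), $Z_T(\theta_v(A)A)$ is the squared Hilbert--Schmidt norm of $X_{0,L}(A)$.
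Now apply (F3) to the direction $-v$ and the insertion $\theta_vA$.
Since $\theta_{-v}\theta_vA=-(-1)^{|A|}A$, we get
\[
0\le Z_T\big(\theta_{-v}\theta_v(A)\,\theta_v(A)\big)=-(-1)^{|A|}Z_T\big(A\,\theta_v(A)\big)=-Z_T\big(\theta_v(A)A\big).
\]
Hence $X_{0,L}(A)=0$.
In a generic configuration on any torus, $O$ is alone in some slab, so the correlation function vanishes.
Continuity gives the general case.
\end{proof}

We discard these operators and assume that $(-1)^{2s}=(-1)^F$ on $V$.
Euclidean motions then act on even insertions without ambiguity, and on odd insertions up to sign.

\subsection{Chessboard norms}

The arguments in this section adapt those of \cite{Gue,SS,FS,FILS} to Definition \ref{def:flat}.
Let $z(L_1,\dots,L_d)$ be the value $Z_T(1)$ on the rectangular torus with the given sides.

\begin{lemma}\label{lem:free}
The function $z$ is positive.
The quotient $\log z(L)/(L_1\cdots L_d)$ is non-increasing in each variable and has a finite limit $-f$ as all $L_i\to\infty$.
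\end{lemma}

\begin{proof}
Fix all sides but the $i$th.
The operators $X_a=X_{0,a}(1)$ in this direction form a self-adjoint semigroup.
So $X_a=X_{a/2}^2\ge0$, and $X_a=X_1^a$ for rational $a$.
Therefore $z=\sum_k\lambda_k^{L_i}$, where the $\lambda_k$ are the positive eigenvalues of $X_1$.
This holds for rational $L_i$, and by (F2) for all $L_i$.
Changing one side at a time, (F4) gives $z>0$ everywhere.
The formula also shows that $z^{1/L_i}$ is non-increasing and $\log z$ is convex in $L_i$.

It remains to find a lower bound.
On $[1,\infty)^d$ the function
\[
k(L)=L_1\cdots L_d\,\log z(1,\dots,1)-\log z(L)
\]
is nonnegative and concave in each variable.
A nonnegative concave function $h$ on $[1,\infty)$ satisfies $h(t)\le t\,h(2)$ for $t\ge2$.
Hence $k(L)\le L_1\cdots L_d\,k(2,\dots,2)$ when all $L_i\ge2$.
\end{proof}

We multiply all $Z_T$ and all slab operators by $e^{f\cdot\mathrm{volume}}$.
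This preserves the axioms and the normalized correlation functions, and arranges that $f=0$ and $z\ge1$.

A \emph{box} is a rectangular box in $\R^d$, with any axes.
An insertion is \emph{in} a box if its support lies in the interior.
For a box $B$ with sides $a_1,\dots,a_d$, let $\Gamma_B$ be the group generated by the reflections in its faces.
The boxes $\gamma B$, $\gamma\in\Gamma_B$, tile $\R^d$.
For a $d$-tuple $N$ of positive even integers, put $|N|=N_1\cdots N_d$.
Let $T_{B,N}$ be the rectangular torus with the axes of $B$ and sides $N_ia_i$.

\begin{definition}
For a homogeneous insertion $W$ in $B$, set
\[
\|W\|_{B,N}=\Big|Z_{T_{B,N}}\Big(\prod_\gamma\gamma W\Big)\Big|^{1/|N|},\qquad \|W\|_B=\inf_N\|W\|_{B,N}.
\]
The product runs over a block of $N_1\times\dots\times N_d$ tiles.
We call it the \emph{array} of $W$.
It is defined up to a sign, which the absolute value removes.
\end{definition}

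Let $X$ be the operator of one layer of the array, perpendicular to the $i$th axis.
By (F3),
\[
\|W\|_{B,N}^{|N|}=\Tr\big((X^\dagger X)^{N_i/2}\big),
\]
which is the $N_i$th power of a Schatten norm.
Schatten norms decrease with the exponent, so $\|W\|_{B,N}$ is non-increasing in each $N_i$.
Thus $\|W\|_B$ is its limit as all $N_i\to\infty$.
Writing $\two=(2,\dots,2)$, we have
\begin{equation}\label{eq:basic}
\|1\|_B=1,\qquad \|gW\|_{gB}=\|W\|_B,\qquad \|W\|_B\le\|W\|_{B,\two}
\end{equation}
for every Euclidean motion $g$.
By (F2), each $\|W\|_{B,N}$ depends continuously on $B$ and on the points of $W$.

A \emph{grid} is a family of hyperplanes, each perpendicular to a vector of an orthonormal frame $f_1,\dots,f_d$, which cuts $\R^d$ into boxes called \emph{cells}.
We need the chessboard estimate for tori that are sheared relative to the grid.

\begin{lemma}\label{lem:chess}
Let $\Lambda$ be a lattice that preserves a grid and contains a nonzero multiple of each $f_i$.
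Put $\Lambda_i=\Lambda\cap\operatorname{span}(f_1,\dots,f_i)$, and define $L_i>0$ by $f_i\cdot\Lambda_i=L_i\Z$.
Suppose that for every cell $c$, with sides $a_i(c)$, the numbers $N_i(c)=L_i/a_i(c)$ are even integers.
Then for any spin structure on $T=\R^d/\Lambda$ and any homogeneous insertions $W_c$ in the cells of $T$,
\[
\Big|Z_T\Big(\prod_cW_c\Big)\Big|\le\prod_c\|W_c\|_{c,N(c)}.
\]
\end{lemma}

\begin{proof}
Cut $T$ along the hyperplanes perpendicular to $f_d$.
This gives slabs of thicknesses $b_1,\dots,b_m$ with sum $L_d$, and operators $X_1,\dots,X_m$.
H\"older's inequality for Schatten norms gives
\[
|\Tr(U_TX_1\cdots X_m)|\le\prod_j\Big(\Tr\big((X_j^\dagger X_j)^{L_d/2b_j}\big)\Big)^{b_j/L_d}.
\]
The $j$th trace is a correlation function on the torus with lattice $\Lambda_{d-1}\oplus\Z L_df_d$, antiperiodic along $f_d$.
Its insertion consists of alternately reflected copies of the $j$th slab.

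Apply the same step to each of these tori in the direction $f_{d-1}$, and continue down to $f_1$.
At the end there is one factor for each cell $c$ of $T$.
It is the absolute value of the correlation function of the array of $W_c$ on the rectangular torus with sides $L_i$, raised to the power $\prod_ia_i(c)/L_i=1/|N(c)|$.
\end{proof}

\begin{corollary}\label{cor:seminorm}
$\|\cdot\|_B$ is a seminorm on the even insertions in $B$.
\end{corollary}

\begin{proof}
Homogeneity is clear.
Expand the array of $W+W'$ and apply Lemma \ref{lem:chess} to each term.
This gives $\|W+W'\|_{B,N}\le\|W\|_{B,N}+\|W'\|_{B,N}$.
\end{proof}

\subsection{The infinite volume limit}

Let $T_k$ be rectangular tori with axes $e_0,\dots,e_{d-1}$, all of whose sides tend to infinity.
Put $\omega_k(W)=Z_{T_k}(W)/Z_{T_k}(1)$.
We say that $\omega_k$ \emph{converges} to $\omega$ if, for all $O_1,\dots,O_n\in V$, the functions $\omega_k(O_1(x_1)\cdots O_n(x_n))$ converge with all derivatives, locally uniformly on the set of distinct points.
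The limit of a convergent subsequence is called an \emph{infinite volume limit}.

\begin{proposition}\label{prop:limit}
The sequence $\omega_k$ has a convergent subsequence.
Every infinite volume limit $\omega$ has the following properties.
\begin{enumerate}[(1)]
\item $\omega(1)=1$, and $\omega$ is translation invariant and vanishes on odd insertions.
\item $\omega(\theta_{e_j}W)=\ol{\omega(W)}$ for all $W$, and $\omega(\theta_{e_j}(A)A)\ge0$ for $A$ supported in $\{x^j>0\}$.
\item Take a grid of congruent cells with axes $e_0,\dots,e_{d-1}$, and homogeneous insertions $W_c$ in finitely many of its cells. Then $|\omega(\prod_cW_c)|\le\prod_c\|W_c\|_c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a grid as in (3).
Keeping one vertex fixed, adjust its spacings so that each side of $T_k$ is an even multiple $N_i^{(k)}$ of the corresponding spacing.
We can do so in such a way that the adjusted cells $c_k$ converge to $c$.
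We have $Z_{T_k}(1)=\|1\|_{c_k,N^{(k)}}^{|N^{(k)}|}$ and $\|1\|_{c_k,N^{(k)}}\ge1$.
So for fixed $N$ and large $k$, Lemma \ref{lem:chess} gives
\[
\Big|\omega_k\Big(\prod_cW_c\Big)\Big|\le\prod_c\|W_c\|_{c_k,N^{(k)}}\le\prod_c\|W_c\|_{c_k,N}.
\]

With a single large cell and $N=\two$, this bounds every derivative of every correlation function, locally uniformly and independently of $k$.
The Arzel\`a--Ascoli theorem and a diagonal argument give a convergent subsequence.
Letting first $k\to\infty$ and then $N\to\infty$ in the same inequality proves (3).
Properties (1) and (2) hold for each $\omega_k$, by (F1) and (F3).
\end{proof}

We fix an infinite volume limit $\omega$ for the rest of the paper.

\section{Rotation invariance}

\subsection{Changing the frame}

A frame is \emph{rational} if it is an orthonormal basis consisting of vectors in $\Q^d$.
A box is rational if its axes form a rational frame and its vertices lie in $\Q^d$.
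A grid is rational if it is periodic and its cells are rational boxes.
Rational unit vectors are dense in the sphere.
Each of them belongs to a rational frame, because it is the image of $e_0$ under a rational orthogonal map.

\begin{lemma}\label{lem:compare}
Let $W$ be an even insertion in a rational box $B$.
Suppose that in some rational grid, with any axes, the insertions $\gamma W$ for $\gamma\in\Gamma_B$ lie in distinct cells $c(\gamma)$.
Choose $N$ such that the lattice of $T_{B,N}$ preserves the grid.
Then
\[
\|W\|_B^{|N|}\le\prod_\gamma\|\gamma W\|_{c(\gamma)},
\]
where the product runs over a block of $N_1\times\dots\times N_d$ tiles.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:chess} to the array of $W$ on $T_{B,kN}$.
The numbers $L_i$ are rational and proportional to $k$, so the lemma applies when $k$ is sufficiently divisible.
Each cell of $T_{B,N}$ occurs $k^d$ times.
Take $k^d$th roots and let $k\to\infty$.
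The empty cells contribute $\|1\|_c=1$.
\end{proof}

\begin{corollary}\label{cor:nested}
If $B'\subseteq B$ are rational boxes with the same axes and $W$ is an even insertion in $B'$, then $\|W\|_B\le\|W\|_{B'}$.
\end{corollary}

\begin{proof}
Use the grid formed by the faces of $B$ and $B'$ and their images under $\Gamma_B$.
Then $c(\gamma)=\gamma B'$.
\end{proof}

Let $C(F,p)$ be the cube of side $p$ with center $0$ and frame $F$.
For a rational frame $F$ and an even insertion $W$, define
\[
\rho_F(W)=\lim_{p\to\infty}\|W\|_{C(F,p)},
\]
with $p$ running through the integers.
The sequence is non-increasing by Corollary \ref{cor:nested}.

\begin{proposition}\label{prop:frame}
The number $\rho_F(W)$ does not depend on the rational frame $F$.
\end{proposition}

\begin{proof}
Let $F=(f_1,\dots,f_d)$ and $F'$ be rational frames.
For $\epsilon\in\{0,1\}^d$, let $\theta^\epsilon$ be the product of the reflections in those $f_i^\perp$ for which $\epsilon_i=1$.
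Take $p$ so large that $W$ is supported in the open ball of radius $p/2$ about $0$.
Choose a multiple $q$ of $p$ such that the lattice spanned by $qF$ is contained in the lattice spanned by $pF'$.

The array of $W$ for the box $C(F,q)$ consists of a translate of $\theta^{\,n\bmod2}W$ at each point $q\sum_in_if_i$, $n\in\Z^d$.
These points are centers of distinct cells of the cubic grid generated by $C(F',p)$.
Lemma \ref{lem:compare} and \eqref{eq:basic} therefore give
\[
\rho_F(W)^{2^d}\le\|W\|_{C(F,q)}^{2^d}\le\prod_\epsilon\|\theta^\epsilon W\|_{C(F',p)}=\prod_\epsilon\|W\|_{C(\theta^\epsilon F',p)}.
\]
The frames $\theta^\epsilon F'$ are rational.
Letting $p\to\infty$, we obtain
\begin{equation}\label{eq:mean}
\rho_F(W)^{2^d}\le\prod_\epsilon\rho_{\theta^\epsilon F'}(W).
\end{equation}

Put $M=\sup_F\rho_F(W)$.
This is finite, since $\rho_F(W)\le\|W\|_{C(F,p),\two}$ and the right side is continuous on the compact space of all frames.
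In \eqref{eq:mean}, keep the factor with $\epsilon=0$, bound the others by $M$, and take the supremum over $F$.
We get $M^{2^d}\le\rho_{F'}(W)M^{2^d-1}$.
So $\rho_{F'}(W)=M$ for every $F'$.
\end{proof}

\begin{corollary}\label{cor:tilted}
If $W$ is an even insertion in a rational box $B$ with any axes, then $|\omega(W)|\le\|W\|_B$.
\end{corollary}

\begin{proof}
Let $F_0$ be the standard frame and $F$ the frame of $B$.
Proposition \ref{prop:limit}(3), Proposition \ref{prop:frame} and Corollary \ref{cor:nested} give, in this order,
$|\omega(W)|\le\rho_{F_0}(W)=\rho_F(W)\le\|W\|_B$.
\end{proof}

\subsection{Insertions on a hyperplane}

An insertion supported on a hyperplane fits in arbitrarily thin boxes, even if it contains derivatives in the normal direction.
This allows us to turn the inequality of Corollary \ref{cor:tilted} into an identity.

\begin{proposition}\label{prop:thin}
If $v$ is a unit vector and $Q$ is supported in $v^\perp$, then $\omega(\theta_vQ)=\ol{\omega(Q)}$.
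\end{proposition}

\begin{proof}
Both sides vanish if $Q$ is odd, so let $Q$ be even.
Rotating $v$ and $Q$ together slightly and using continuity, we may assume that $v$ is rational.
It is enough to prove
\begin{equation}\label{eq:claim}
\theta_vQ=-Q\quad\Longrightarrow\quad\re\omega(Q)\le0.
\end{equation}
Indeed, the general case follows by applying \eqref{eq:claim} to $\pm(Q-\theta_vQ)$ and $\pm i(Q+\theta_vQ)$.

So let $\theta_vQ=-Q$.
Extend $v$ to a rational frame, and choose a rational box $K\subset v^\perp$ with the support of $Q$ in its interior.
Write $[b,b']$ for the box $K\times[b,b']$, and $Q_b=\tau_{bv}Q$.
Fix a rational $0<a<1/2$, an even integer $n$ and a real $t>0$.

The array of $1+tQ$ for the thin box $[-a/2,a/2]$ has $1+(-1)^ktQ_{ka}$ in its $k$th tile along $v$.
Merging $n$ consecutive tiles shows that it is also the array of
\[
P_t=\prod_{k=0}^{n-1}\big(1+(-1)^ktQ_{ka}\big)\qquad\text{for the box}\qquad B_n=[-a/2,\,na-a/2].
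\]
Hence $\|1+tQ\|_{[-a/2,a/2]}^n=\|P_t\|_{B_n}$.
Put $D=Q-Q_a$.
The coefficient of $t$ in the polynomial $P_t$ is $\sum_{j=0}^{n/2-1}\tau_{2jav}D$.
By Corollaries \ref{cor:tilted} and \ref{cor:seminorm},
\[
|1+t\omega(Q)|^n\le\|P_t\|_{B_n}\le1+t\sum_{j=0}^{n/2-1}\|\tau_{2jav}D\|_{B_n}+O(t^2).
\]
Comparing derivatives at $t=0$ gives
\begin{equation}\label{eq:sum}
n\re\omega(Q)\le\sum_{j=0}^{n/2-1}\|\tau_{2jav}D\|_{B_n}.
\end{equation}

If $[2ja-1,2ja+1]\subseteq B_n$, Corollary \ref{cor:nested} bounds the $j$th term by $\delta(a)=\|D\|_{[-1,1]}$.
The number of other $j$ is bounded independently of $n$, and each of those terms is at most $\|D\|_{[-a/2,3a/2]}$.
Dividing \eqref{eq:sum} by $n$ and letting $n\to\infty$, we find $\re\omega(Q)\le\delta(a)/2$.
Finally, $\delta(a)\le\|Q-Q_a\|_{[-1,1],\two}$, which tends to $0$ with $a$ by (F2).
\end{proof}

\begin{corollary}\label{cor:line}
If $Q$ is supported on a line through $0$, then $\omega(JQ)=0$ for all $J\in\mathfrak{so}_d$, and $\omega(gQ)=\omega(Q)$ for all $g\in\Spin_d$.
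\end{corollary}

\begin{proof}
Let $w$ span the line, and let $v\perp w$ be a unit vector.
Let $J$ generate the rotations $R_\alpha=e^{\alpha J}$ of the plane spanned by $v$ and $w$.
The insertion $JQ$ is supported in $v^\perp$, and $\theta_vJ=-J\theta_v$.
So Proposition \ref{prop:thin} gives
\[
\ol{\omega(JQ)}=-\omega(J\theta_vQ).
\]
On the other hand, $R_\alpha Q$ is supported in $(R_\alpha v)^\perp$, and $\theta_{R_\alpha v}R_\alpha=R_\alpha\theta_v$.
The same proposition gives $\ol{\omega(R_\alpha Q)}=\omega(R_\alpha\theta_vQ)$.
Differentiating at $\alpha=0$,
\[
\ol{\omega(JQ)}=+\omega(J\theta_vQ).
\]
Hence $\omega(JQ)=0$.

The elements $J$ for which this holds for all $Q$ on the line form a Lie subalgebra, because $JQ$ is again supported on the line.
The elements just considered generate $\mathfrak{so}_d$, which proves the first claim.
For any $J$ the insertion $e^{\alpha J}Q$ is supported on a line through $0$.
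So $\omega(e^{\alpha J}Q)$ has derivative zero in $\alpha$, which proves the second.
\end{proof}

\subsection{Energy and momentum}

We now call $x^0$ time, write $x=(x^0,\bx)$ and put $\theta=\theta_{e_0}$.
On insertions supported in $\{x^0>0\}$, the form $\langle A,B\rangle=\omega(\theta(A)B)$ is positive semidefinite.
Let $\cH$ be the Hilbert space it defines, $[A]$ the class of $A$, and $\Omega=[1]$.

Since $\omega$ is smooth, $[O_1(x_1)\cdots O_n(x_n)]$ is a smooth $\cH$-valued function of the points.
Its derivatives are the classes of the corresponding differentiated monomials.
In particular, the \emph{time-ordered vectors}, those with $0<x_1^0<\dots<x_n^0$ and no derivatives, span a dense subspace.

\begin{lemma}\label{lem:bounded}
Let $O\in V$ be homogeneous, and let $r>0$.
Then
\[
\hat O_r[A]=[O(re_0)\,\tau_{2re_0}A]
\]
defines a bounded operator with adjoint $\widehat{\theta O}_r$, and $\|\hat O_r\|\le\|O(0)\|_{C(F_0,2r)}$.
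Likewise, $[A]\mapsto[\tau_{2re_0}A]$ is a self-adjoint contraction.
\end{lemma}

\begin{proof}
Translation invariance shows that $\hat O_r$ and $\widehat{\theta O}_r$ are formal adjoints.
Put $S=\widehat{\theta O}_r\hat O_r$ and $\kappa=\|O(0)\|_{C(F_0,2r)}$.
Consider the cubic grid of side $2r$ with a cell centered at $re_0$, and let $A$ avoid its walls.

The number $\langle A,S^nA\rangle$ is the value of $\omega$ on the product of $\theta A$, a row of $2n$ operators $O$ or $\theta O$ at centers of cells, and a translate of $A$ by a period of the grid.
By Proposition \ref{prop:limit}(3) and \eqref{eq:basic}, it is at most $C_A\kappa^{2n}$, with $C_A$ independent of $n$.
For $n$ a power of $2$, repeated use of the Cauchy--Schwarz inequality gives
\[
\langle A,SA\rangle\le\langle A,A\rangle^{1-1/n}\langle A,S^nA\rangle^{1/n}.
\]
Letting $n\to\infty$ gives $\langle A,SA\rangle\le\kappa^2\langle A,A\rangle$.
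By continuity this holds for all $A$.
The same proof applies with $1$ in place of $O(re_0)$ and $\kappa=1$.
\end{proof}

Spatial translations act unitarily on $\cH$, and all translations act strongly continuously.
So translation by $x$, for $x^0\ge0$, is
\[
U(x)=e^{-x^0H+i\bx\cdot P}
\]
for commuting self-adjoint operators $H\ge0$ and $P_1,\dots,P_{d-1}$.
For time-ordered points and small $r$,
\begin{equation}\label{eq:ordered}
[O_1(x_1)\cdots O_n(x_n)]=U(x_1-re_0)\,\hat O_{1,r}\,U(x_2-x_1-2re_0)\,\hat O_{2,r}\cdots\hat O_{n,r}\Omega.
\end{equation}
By Proposition \ref{prop:limit}, the same construction works with any $e_j$ as the time direction.

Let $\Pi$ be the joint spectral projection onto the cone $\{|P_j|\le24H\text{ for all }j\}$.
The constant plays no role and will be improved in Section \ref{sec:wightman}.

\begin{lemma}\label{lem:axis}
If $A$ is supported on the positive time axis, then $\Pi[A]=[A]$.
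\end{lemma}

\begin{proof}
We may assume that $A$ is homogeneous.
Let $\mu$ be the joint spectral measure of $H$ and $P_j$ in the vector $[A]$.
The function
\[
s\mapsto\omega\big(\theta(A)\,\tau_{te_0+se_j}A\big)=\int e^{-tE+isp}\,d\mu(E,p)
\]
is smooth.
So its $2k$th derivative at $0$ is $(-1)^k\int p^{2k}e^{-tE}d\mu$.
This derivative is the value of $\omega$ on an insertion supported on the time axis, which we may rotate by Corollary \ref{cor:line}.

Let $R$ be the rotation through $\pi/4$ that takes $e_0$ to $u=(e_0+e_j)/\sqrt2$ and $e_j$ to $u'=(e_j-e_0)/\sqrt2$.
Put $A'=R\theta A$, $A''=RA$ and
\[
G(b,b')=\omega\big(A'\,\tau_{be_0+b'e_j}A''\big),\qquad b,b'>0.
\]
Then $(-1)^k\int p^{2k}e^{-tE}d\mu$ is the $2k$th derivative of $G$ in the direction $u'$ at the point $b=b'=t/\sqrt2$.

The insertion $A''$ is supported in $\{x^0>0,\ x^j>0\}$, and $A'$ in the opposite quadrant.
Writing $G(b,b')=\langle[\theta A'],e^{-bH+ib'P_j}[A'']\rangle$, we see that $G$ extends holomorphically to $\re b>0$, with a bound independent of $b$ and $b'$.
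Using $e_j$ as the time direction, it also extends boundedly to $\re b'>0$ for fixed real $b$.

Apply Lemma \ref{lem:bernstein} to the square of half-side $t/4$ centered at $b=b'=t/\sqrt2$.
It shows that $G$ is holomorphic on the bidisc of radius $t/12$ about this point, with a bound $M$ independent of $t$.
Cauchy's estimates give $\int p^{2k}e^{-tE}d\mu\le M\,(2k)!\,(12/t)^{2k}$.
Summing over $k$,
\[
\int\cosh(tp/24)\,e^{-tE}\,d\mu\le\tfrac43M\qquad\text{for all }t>0.
\]
Letting $t\to\infty$ shows that $\mu$ is supported in $\{|p|\le24E\}$.
\end{proof}

\begin{proposition}\label{prop:analytic}
We have $\Pi=1$.
The time-ordered vectors are real-analytic functions of their points.
\end{proposition}

\begin{proof}
The operator $U(x)\Pi$ extends to a norm-holomorphic function on the set where $\re x^0>24\sum_j|\im x^j|$.
So the second claim follows from the first and \eqref{eq:ordered}.

We show by induction on $n$ that $\Pi$ fixes the time-ordered vectors with $n$ operators.
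It fixes $\Omega$.
Since $\Pi$ commutes with $U$, it suffices to treat \eqref{eq:ordered} with $x_1=re_0$.
In that formula, each $U(x_{i+1}-x_i-2re_0)$ is applied to a time-ordered vector with fewer than $n$ operators.
By induction we may insert $\Pi$ after each of them.
The resulting vector $\Psi$ is therefore a real-analytic function of the differences $x_{i+1}-x_i$, on the convex region where their time components exceed $2r$.

At a configuration on the time axis, every derivative of $\Psi$ is the class of an insertion supported on the positive time axis.
By Lemma \ref{lem:axis}, $(1-\Pi)\Psi$ vanishes there to infinite order.
Hence it vanishes identically.
\end{proof}

\begin{theorem}[Main Theorem]\label{th:main}
In a flat field theory, the normalized correlation functions on rectangular tori with fixed axes and all sides tending to infinity have convergent subsequences.
Every limit $\omega$ is invariant under $\R^d\rtimes\Spin_d$.
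For every unit vector $v$ it satisfies $\omega(\theta_vW)=\ol{\omega(W)}$, and $\omega(\theta_v(A)A)\ge0$ for $A$ supported in $\{v\cdot x>0\}$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:limit}, it only remains to prove invariance under $\Spin_d$.
For $J\in\mathfrak{so}_d$ and $O_1,\dots,O_n\in V$, consider
\[
\Phi(x_1,\dots,x_n)=\omega\big(J\cdot O_1(x_1)\cdots O_n(x_n)\big).
\]
This function is obtained from correlation functions by applying first-order differential operators with polynomial coefficients.
By Proposition \ref{prop:analytic} and translation invariance, it is real-analytic on the convex region $x_1^0<\dots<x_n^0$.

At a configuration on the time axis, each derivative of $\Phi$ has the form $\omega(JQ)$ with $Q$ supported on that axis.
These numbers vanish by Corollary \ref{cor:line}, so $\Phi=0$ on the region.
The same holds for every ordering of the times, and hence everywhere by continuity.
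Since $\Spin_d$ is connected, $\omega$ is invariant.
\end{proof}

\begin{corollary}
If $O$ lies in a nontrivial irreducible representation of $\Spin_d$, then $\omega_k(O(x))\to0$, without passing to a subsequence.
\end{corollary}

\begin{proof}
Every subsequence has a further subsequence along which the limit exists.
That limit is an invariant functional on the representation, so it is zero.
\end{proof}

\section{Wightman fields}\label{sec:wightman}

\subsection{Tempered operators}

\begin{definition}\label{def:tempered}
The space $V$ is \emph{tempered} if every correlation function of $2^d$ operators from $V$, placed at the points $\{0,r\}^d$ of the rectangular torus $\R^d/2r\Z^d$, is $O(r^{-N})$ as $r\to0$, for some $N$ depending on the operators.
\end{definition}

\begin{example}
In a scale invariant theory, these correlation functions are powers of $r$ for operators of definite scaling dimension.
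Any space of local operators spanned by such operators is therefore tempered.
\end{example}

Assume from now on that $V$ is tempered.
Lemma \ref{lem:bounded} and \eqref{eq:basic} give
\begin{equation}\label{eq:poly}
\|\hat O_r\|\le Cr^{-N},\qquad 0<r\le1.
\end{equation}
Since $\hat O_{r+s}=e^{-sH}\hat O_re^{-sH}$, there is a sesquilinear form, again written $O$, such that $e^{-rH}Oe^{-rH}=\hat O_r$ for all $r$.
Let $\cD=\bigcap_kD(H^k)$, with its Fr\'echet topology, and put
\[
\phi_O(t,\bx)=e^{itH+i\bx\cdot P}\,O\,e^{-itH-i\bx\cdot P}.
\]
The next lemma is the usual passage from energy bounds to fields; compare \cite{FHe}.

\begin{lemma}\label{lem:smear}
The form $\phi_O(t,\bx)$ extends continuously to $\cD\times\cD$.
Smeared with a Schwartz function of $t$, or of $(t,\bx)$, it is a continuous operator $\cD\to\cD$ that depends continuously on the test function.
\end{lemma}

\begin{proof}
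Let $E_m$ be the spectral projection of $H$ for $[m-1,m)$, $m\ge1$.
Taking $r=1/\max(m,m')$ in \eqref{eq:poly} gives
\[
\|E_mOE_{m'}\|\le Ce^2\max(m,m')^N.
\]
This proves the first claim.
If $|m-m'|\ge2$, the map $Y\mapsto[H,Y]$ on operators of the form $Y=E_mYE_{m'}$ has an inverse of norm at most $(|m-m'|-1)^{-1}$.
Integrating by parts $l$ times in $t$, we find
\[
\|E_m\phi_O(h,\bx)E_{m'}\|\le C_l\big(\|h\|_{L^1}+\|h^{(l)}\|_{L^1}\big)(1+|m-m'|)^{-l}\max(m,m')^N
\]
for every $l$, uniformly in $\bx$.
This proves the second claim.
\end{proof}

\subsection{The Spin-Statistics and CRT Theorems}

Let $J_{ij}$ be the generators of $\mathfrak{so}_d$.
The Lorentz algebra is the real form of its complexification spanned by the spatial $J_{ij}$ and the $iJ_{0j}$.
So the connected Lorentz spin group $\Spin_0(1,d-1)$ acts on $V$.
The antilinear map $\theta$ commutes with this action, because it commutes with the spatial $J_{ij}$ and anticommutes with the $J_{0j}$.
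We say that $O$ has \emph{integer} or \emph{half-integer spin} according as $(-1)^{2s}O=O$ or $(-1)^{2s}O=-O$.

\begin{theorem}\label{th:wightman}
Let $\omega$ be an infinite volume limit of a flat field theory with tempered local operators.
The operator-valued tempered distributions $\phi_O$, $O\in V$, have the following properties on the domain $\cD_0$ that they generate from $\Omega$.
\begin{enumerate}[(1)]
\item The domain $\cD_0$ is dense in $\cH$, and $\phi_O(f)^\dagger\supseteq\phi_{\theta O}(\bar f)$. The vacuum expectation values are the boundary values of the analytic continuation of $\omega$ in time.
\item There is a strongly continuous unitary representation of $\R^{1,d-1}\rtimes\Spin_0(1,d-1)$ that fixes $\Omega$ and under which the fields are covariant. The energy-momentum spectrum lies in the closed forward light cone.
\item At spacelike separation, two fields anticommute if both have half-integer spin, and commute if at least one has integer spin.
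\item There is an antiunitary operator $\Theta$ fixing $\Omega$ such that
\[
\Theta\,\phi_O(t,x^1,x^2,\dots)\,\Theta^{-1}=i^{|O|}\,\phi_{\theta_{e_1}O}(-t,-x^1,x^2,\dots),\qquad |O|\in\{0,1\}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The adjoint formula follows from Lemma \ref{lem:bounded}.
By \eqref{eq:ordered} and \eqref{eq:poly}, the vector
\[
U(x_1)\,O_1\,U(x_2-x_1)\,O_2\cdots O_n\Omega
\]
is holomorphic in the times on the region $0<\re x_1^0<\dots<\re x_n^0$, with polynomial bounds near the boundary.
As $\epsilon\to0$, the operators $e^{-\epsilon H}$ tend strongly to $1$ on $\cD$.
So by Lemma \ref{lem:smear}, the boundary value at $x_k^0=-it_k$ is $\phi_{O_1}(t_1,\bx_1)\cdots\phi_{O_n}(t_n,\bx_n)\Omega$.
Pairing with $\Omega$ gives the claim about vacuum expectation values.
A holomorphic function with zero boundary value vanishes.
Hence a vector orthogonal to $\cD_0$ is orthogonal to all time-ordered vectors, and is zero.

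(2) By Theorem \ref{th:main}, $\omega(J\cdot O_1(x_1)\cdots O_n(x_n))=0$ for all $J\in\mathfrak{so}_d$.
These are linear differential equations with polynomial coefficients.
They persist for complex times and for the boundary values.
Substituting $x^0=-it$ turns the equation for $iJ_{0j}$ into infinitesimal invariance under a boost.
So the vacuum expectation values are invariant under the connected Poincar\'e spin group.
Since $\theta$ commutes with the Lorentz action on $V$, transforming the fields defines isometries of $\cD_0$.
These form a strongly continuous representation that extends the translations.
The spectrum is Lorentz invariant and satisfies $H\ge0$, so it lies in the forward cone.

(3) Let $O_1,O_2$ be homogeneous, and put $\sigma=(-1)^{|O_1||O_2|}$.
By Lemma \ref{lem:spinstat}, $\sigma=-1$ precisely when both have half-integer spin.
Fix spatial points $\by_1,\by_2$ with $\ell=y_2^1-y_1^1>0$.
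Let $A$ and $B$ be homogeneous insertions supported in $\{x^0>1,\ x^1>y_2^1\}$, and consider
\[
F(s)=\omega\big(\theta(A)\,O_1(s,\by_1)\,O_2(0,\by_2)\,B\big),\qquad -1<s<1.
\]

First use $e_1$ as the time direction.
The operator $O_1$ lies at distance $\ell$ before all the others.
So for any $b<\ell$ we can write $F(s)=\langle\xi,e^{-bH'-isP'}\eta\rangle$ with fixed vectors $\xi,\eta$.
Here $H'$ is the energy for this time direction, and $P'$ is the momentum along $e_0$.
By Theorem \ref{th:main} this Hilbert space is a rotated copy of $\cH$, so $|P'|\le H'$ by (2).
Hence $F$ extends holomorphically to the strip $|\im s|<\ell$.

Now use $e_0$ as the time direction, and write $O(x)=U(x)OU(x)^{-1}$ as forms.
Since $[A]$ and $[B]$ lie in the range of $e^{-H}$, we have
\[
F(s)=\begin{cases}
\ \ \langle[A],\,O_1(s,\by_1)\,O_2(0,\by_2)\,[B]\rangle, & -1<s<0,\\
\sigma\langle[A],\,O_2(0,\by_2)\,O_1(s,\by_1)\,[B]\rangle, & \ \ 0<s<1.
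\end{cases}
\]
These expressions are holomorphic for $-1<\re s<0$ and for $0<\re s<1$ respectively.
By the previous paragraph, their boundary values at $s=-it$ agree for $|t|<\ell$.
So for every test function $h$ supported in $(-\ell,\ell)$, the form
\begin{equation}\label{eq:comm}
\phi_{O_1}(h,\by_1)\,\phi_{O_2}(0,\by_2)-\sigma\,\phi_{O_2}(0,\by_2)\,\phi_{O_1}(h,\by_1)
\end{equation}
vanishes on the pair $([A],[B])$.

By Proposition \ref{prop:analytic}, the classes of insertions supported in $\{x^0>0,\ x^1>y_2^1\}$ are dense in $\cH$.
The map $e^{-H}\colon\cH\to\cD$ is continuous with dense range, so the vectors $[A]$ span a dense subspace of $\cD$.
The form \eqref{eq:comm} is continuous on $\cD\times\cD$ by Lemma \ref{lem:smear}, and therefore it vanishes.

By translation covariance, the graded commutator of $\phi_{O_1}(t_1,\by_1)$ and $\phi_{O_2}(t_2,\by_2)$ vanishes on the open set $|t_1-t_2|<y_2^1-y_1^1$.
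The images of this set under spatial rotations and under exchange of the two points cover all spacelike pairs.

(4) The reflection $\theta_{e_1}$ preserves the half-space $\{x^0>0\}$, and $\theta\theta_{e_1}=(-1)^F\theta_{e_1}\theta$.
For homogeneous $A$ and $B$ of the same parity, it follows that
\[
\langle\theta_{e_1}A,\theta_{e_1}B\rangle=(-1)^{|A|}\,\omega\big(\theta_{e_1}(B\,\theta(A))\big)=(-1)^{|A|}\,\ol{\omega(B\,\theta(A))}=\ol{\langle A,B\rangle}.
\]
For different parities both sides vanish.
So $I[A]=[\theta_{e_1}A]$ defines an antiunitary involution.
It commutes with $e^{-tH}$ and reflects the translations in $x^1$.
Because $\theta_{e_1}$ reverses the order of factors,
\[
I\,\hat O_r\,I=\widehat{\theta_{e_1}O}_r\,\big((-1)^F\big)^{|O|}.
\]
Let $K$ act as $1$ on even vectors and as $i$ on odd vectors.
Then $\Theta=KI$ has the stated property.
\end{proof}

\begin{remark}
For even $d$, composing $\Theta$ with rotations through $\pi$ in the planes $(x^2,x^3),(x^4,x^5),\dots$ gives the PCT operator.
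The CRT operator is thus the reflection structure of the functorial theory, applied to a spatial direction.
\end{remark}

\begin{remark}
Theorem \ref{th:wightman} does not assert that the vacuum is unique.
This can already fail for a topological theory with more than one local operator.
We have also not shown that $\omega$ is independent of the subsequence.
Segal's axioms impose no growth condition at short distances, which is why temperedness is a hypothesis in Theorem \ref{th:wightman}.
Theorem \ref{th:main} holds without it.
\end{remark}

\appendix

\section{Separate analyticity}

We used the following form of a classical theorem of Bernstein \cite{Ber}.

\begin{lemma}\label{lem:bernstein}
Let $G$ be continuous on $[-1,1]^2$.
Suppose that, for each fixed value of either variable, $G$ extends holomorphically in the other variable to the disc of radius $2$, with absolute value at most $M$.
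Then $G$ extends holomorphically to the bidisc of radius $1/3$, with absolute value at most $CM$ for a universal constant $C$.
\end{lemma}

\begin{proof}
For $\varrho>1$, let $\mathcal E_\varrho$ be the closed ellipse with foci $\pm1$ whose semi-axes have sum $\varrho$.
The disc of radius $2$ contains $\mathcal E_3$, and $\mathcal E_{3/2}$ contains the disc of radius $1/3$.
Expand $G=\sum c_{mn}T_m\otimes T_n$ in Chebyshev polynomials.
The one-variable estimate for Chebyshev coefficients, applied in either variable, gives
\[
|c_{mn}|\le4M\,3^{-\max(m,n)}\le4M\,3^{-(m+n)/2}.
\]
On $\mathcal E_{3/2}$ we have $|T_m|\le(3/2)^m$.
Since $3/2<\sqrt3$, the series converges uniformly on $\mathcal E_{3/2}\times\mathcal E_{3/2}$ and is bounded by a universal multiple of $M$.
\end{proof}

\end{document}
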